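\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Products of matrices of free random variables and Lyapunov spectra of large random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that free probability computes the Lyapunov spectrum of every almost surely invertible matrix polynomial in large independent GUE matrices. The number of factors and the dimension may tend to infinity in either order, or together at any rates. The limit is given by a pair of matrix equations whose size does not grow with the dimension. The proof rests on a free version of Furstenberg's theorem: under a primitivity condition, all subspaces of a given trace grow at the same rate. It also applies to ensembles without invariance or densities. As an application we obtain the Lyapunov spectrum of the Wegner orbital model, in closed form at the center of the band. We also extend Kargin's linear bound for norms of free products to matrices of free variables.
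\end{abstract}

\section{Introduction and statement of results}

Long products of free random variables are well understood. Let $X_1,X_2,\dots$ be free and identically distributed and put $\Pi_k=X_k\cdots X_1$. Kargin \cite{Kar} showed that $\|\Pi_k\|^2$ exceeds $\tau(\Pi_k^*\Pi_k)$ by a factor at most of order $k$. Arizmendi and Vargas \cite{AV} gave a combinatorial proof which allows different distributions. Moreover, the distribution of $k^{-1}\log|\Pi_k|$ has a limit, which can be read off from the $S$-transform \cite{Kar2,Tu,HM}.

The model behind these results is a product of $k$ independent copies of an $n\times n$ random matrix. Its \emph{Lyapunov exponents} $\gamma_1\geq\dots\geq\gamma_n$ are the limits, as $k\to\infty$, of the logarithms of the singular values divided by $k$. They can rarely be computed, and one would like free probability to give them for large $n$. This requires an exchange of limits, since freeness describes $n\to\infty$ with $k$ fixed.

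The exchange has been justified for rotation invariant matrices \cite{Ne,HP,GS} and for matrices with i.i.d.\ entries \cite{IN,HJ}. Such matrices act in essentially the same way on all subspaces of a given dimension. This fails for matrices with a block structure, such as transfer matrices. For the latter a quantitative Furstenberg theory has recently been developed \cite{Dr}, but we know of no general result giving even the existence of a limiting spectrum.

We treat this problem for matrices made of $d\times d$ blocks of size $N$, with $d$ fixed. The limiting object is a $d\times d$ matrix $X$ with entries in a tracial $W^*$-probability space $(\N,\varphi)$. Put
\[E=\mathrm{id}\otimes\varphi:M_d(\N)\to M_d(\CC),\qquad \tau=\tr\circ E,\qquad \Delta(X)=\exp\tau(\log|X|),\]
where $\tr$ is the normalized trace. Let $X_1,X_2,\dots$ be copies of $X$ whose families of entries are free, and let $\Pi_k=X_k\cdots X_1$. If $\Delta(X)>0$, the distribution of $k^{-1}\log|\Pi_k|$ converges to a probability measure $\nu_X$ (Theorem \ref{formula} below). We denote by $\rho$ the spectral radius of the map $\eta(b)=E(XbX^*)$ on $M_d(\CC)$.

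Our main result is the following.

\begin{theorem}\label{main}
Let $P$ be a $d\times d$ matrix of non-commutative polynomials and let $H_1,\dots,H_r$ be independent normalized $N\times N$ GUE matrices. Suppose that $X^{(N)}=P(H_1,\dots,H_r)$ is almost surely invertible for all large $N$. Let $X=P(x_1,\dots,x_r)$, where the $x_i$ are free standard semicirculars. Then $\Delta(X)>0$ and the following hold.

i) The empirical distribution of the $dN$ Lyapunov exponents of $X^{(N)}$ converges weakly to $\nu_X$.

ii) Let $\Pi^{(N)}_k$ be a product of $k$ independent copies of $X^{(N)}$. As $\min(k,N)\to\infty$, the empirical spectral distribution of $k^{-1}\log|\Pi^{(N)}_k|$ converges weakly to $\nu_X$ in probability.

iii) The largest Lyapunov exponent converges to $\max\mathrm{Supp}(\nu_X)=\frac12\log\rho$.
\end{theorem}

Polynomials in complex Ginibre matrices and their adjoints are a special case. The limit is computed as follows.

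\begin{theorem}\label{formula}
Let $\Delta(X)>0$ and let $u$ be a Haar unitary, free from the entries of $X$. Then $\nu_X$ exists and, for all real $t$,
\begin{equation}\label{det}
\int\max(\gamma,t)\,d\nu_X(\gamma)=\log\Delta(X-e^tI_d\otimes u).
\end{equation}
For each $\ep>0$ there is a unique pair of positive definite $a,b\in M_d(\CC)$ with
\begin{equation}\label{system}
\begin{split}
E\big[(a+\ep+X(b+\ep)^{-1}X^*)^{-1}\big]&=(a+e^{2t}b^{-1})^{-1},\\
E\big[(b+\ep+X^*(a+\ep)^{-1}X)^{-1}\big]&=(b+e^{2t}a^{-1})^{-1}.
\end{split}
\end{equation}
If $t$ is not an atom, then $\nu_X((-\infty,t])=\lim_{\ep\to0}\tr\big[ab(e^{2t}+ab)^{-1}\big]$.
\end{theorem}

Theorem \ref{formula} follows rather quickly from work of Haagerup and Schultz \cite{HS} and from operator-valued subordination, used as in \cite{BSS}. The main work lies in the exchange of limits, which we prove for a wider class of ensembles.

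Write $X=\sum_ja_j\otimes y_j$, with $a_j\in M_d(\CC)$ and linearly independent $y_j\in\N$. We call $X$ \emph{primitive} if, for some $m$, the products $a_{j_1}\cdots a_{j_m}$ span $M_d(\CC)$. We also write $\tau$ for the normalized trace of $M_{dN}(\CC)$, and $\log^\pm=\max(\pm\log,0)$.

\begin{theorem}\label{general}
Let $X^{(N)}$ be random invertible $dN\times dN$ matrices such that:

(A1) $\sup_N\EE\,\tau(|X^{(N)}|^2)<\infty$, and $\PP(\|X^{(N)}\|>K)\to0$ for some $K$.

(A2) The blocks of $X^{(N)}$ converge in $*$-distribution to the entries of $X$, in probability. Along any subsequence they are asymptotically free, in probability, from any norm-bounded deterministic family with a limit $*$-distribution.

(A3) The random variables $\tau(\log^-|X^{(N)}|)$ are uniformly integrable. In addition, either (a) $\tau(\log|X^{(N)}|)\to\log\Delta(X)$ in probability, or (b) the law of $X^{(N)}$ is invariant under conjugation by $I_d\otimes U$ for all unitary $U$.

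If $X$ is primitive, then statements i) and ii) of Theorem \ref{main} hold.
\end{theorem}

Primitivity cannot be dropped here (Example \ref{kifer}). It is not needed in Theorem \ref{main}, because a polynomial model can be split exactly into primitive pieces.

Consider for instance the Wegner orbital model $\psi_{n+1}+\psi_{n-1}+\sigma H_n\psi_n=\lambda\psi_n$, with $\psi_n\in\CC^N$. Here the $H_n$ are independent copies of a normalized real or complex Wigner matrix $H$ whose entries have all moments. The entries may be discrete.

\begin{corollary}\label{wegner}
Let $\lambda\in\mathbb R$ and $\sigma>0$. The distribution of the Lyapunov exponents of the transfer matrix $\left(\begin{smallmatrix}\lambda-\sigma H&-I\\ I&0\end{smallmatrix}\right)$ converges as $N\to\infty$, and the limit depends only on $\lambda$ and $\sigma$. For $\lambda=0$,
\[\gamma_j\to\tfrac12\,\mathrm{arcsinh}\big(\tfrac12\sigma^2(1-\theta)\big)\qquad\text{when } j/N\to\theta\in(0,2).\]
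\end{corollary}

Finally, we extend the bound of \cite{Kar,AV} to matrices, and we show that the norm grows at the rate given by the edge of $\nu_X$.

\begin{theorem}\label{growth}
If $\Delta(X)>0$, then
\[\max\mathrm{Supp}(\nu_X)=\tfrac12\log\rho=\lim_{k\to\infty}k^{-1}\log\|\Pi_k\|.\]
If $X$ is also primitive, then $\|\Pi_k\|^2\leq Ck\rho^k$, with $C$ independent of $k$.
\end{theorem}

Our strategy for Theorem \ref{general} is modelled on the continuity argument of Furstenberg and Kifer \cite{FuKi}. It needs a lower bound on the growth of volumes which is uniform in the initial subspace. The key observation is that a bounded number of primitive free factors puts any two subspaces in general position. We obtain no rate of convergence, and no information on individual spacings.

Section 2 fixes notation. In Section 3 we prove Theorem \ref{formula} and the free Furstenberg theorem. Section 4 is devoted to Theorem \ref{growth}, and Section 5 to Theorems \ref{general} and \ref{main}. Examples are given in Section 6. An estimate for determinants is proved in the Appendix.

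\section{Preliminaries}

\subsection{Singular values and volumes}

For $Y$ in a tracial von Neumann algebra, let $\mu_s(Y)$, $0<s<1$, be its decreasing singular value function \cite{FK}. Put
\[S_\theta(Y)=\int_0^\theta\log\mu_s(Y)\,ds,\]
so that $S_1=\log\Delta$. For an $n\times n$ matrix, $nS_{j/n}(Y)=\log\|\wedge^jY\|$. For every projection $V$,
\begin{gather}
S_\theta(YZ)\leq S_\theta(Y)+S_\theta(Z),\quad\text{with equality if }\theta=1,\label{sub}\\
\mu_{s+\tau(1-V)}(Y)\leq\mu_s(YV)\leq\mu_s(Y).\label{inter}
\end{gather}

If $\Delta(Y)>0$, then $Y$ is injective with dense range. We write $Y\cdot V$ for the range projection of $YV$. The map $V\mapsto Y\cdot V$ is a trace-preserving automorphism of the lattice of projections, whose inverse we denote by $V\mapsto Y^{-1}\cdot V$. The \emph{volume growth} of $Y$ on $V$ is
\[\ell(Y,V)=S_{\tau(V)}(YV).\]
By (\ref{inter}) and the multiplicativity of the determinant in the corner defined by $V$,
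\begin{equation}\label{cocycle}
-\tau(\log^-|Y|)\leq\ell(Y,V)\leq S_{\tau(V)}(Y),\qquad \ell(ZY,V)=\ell(Z,Y\cdot V)+\ell(Y,V).
\end{equation}

\subsection{Matrices of free variables}

We call elements of $M_d(\N)$ \emph{free} if their entries lie in free subalgebras of $\N$. This is freeness with amalgamation over $M_d(\CC)$. We identify $M_d(\CC)$ with $M_d(\CC)\otimes1$, and $y\in\N$ with $I_d\otimes y$. Matrices over a free product act from the left on $\CC^d\otimes L^2$, where $L^2$ is spanned by the unit vector $\Omega$ and the reduced words in centered letters. See \cite{MS} for background.

Choosing the $y_j$ orthonormal, we have $\eta(b)=\sum_ja_jba_j^*$. Its dual is $\eta_*(b)=E(X^*bX)$, and $E(\Pi_kb\Pi_k^*)=\eta^k(b)$. The Perron--Frobenius theory of completely positive maps \cite{EHK,SPWC} gives the following alternative.

\begin{proposition}\label{PF}
Let $X\neq0$. If $X$ is primitive, there are positive definite $p,q\in M_d(\CC)$ with $\eta(p)=\rho p$ and $\eta_*(q)=\rho q$. If not, then for some $m$ and some orthonormal basis of $\CC^d$, the matrix $\Pi_m$ is block upper triangular with two diagonal blocks of smaller size.
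\end{proposition}

We will also use subordination \cite{Vo,BMS}. Let $\mathbf x,\mathbf y$ be free self-adjoint elements of $M_n(\N)$, and let $z\in M_n(\CC)$ have positive definite imaginary part. Put $G_{\mathbf x}(w)=E[(w-\mathbf x)^{-1}]$. There is a unique pair $\omega_1,\omega_2$, with positive definite imaginary parts, such that
\begin{equation}\label{subord}
G_{\mathbf x}(\omega_1)=G_{\mathbf y}(\omega_2)=(\omega_1+\omega_2-z)^{-1}.
\end{equation}
It is the limit, from any starting point, of the alternating iteration $\omega_2\leftarrow G_{\mathbf x}(\omega_1)^{-1}-\omega_1+z$, $\omega_1\leftarrow G_{\mathbf y}(\omega_2)^{-1}-\omega_2+z$. The conditional expectation of $(z-\mathbf x-\mathbf y)^{-1}$ onto the algebra generated by $\mathbf y$ and $M_n(\CC)$ is $(\omega_2-\mathbf y)^{-1}$.

\section{Main formulas}

From now on we assume $\Delta(X)>0$.

\begin{proof}[Proof of Theorem \ref{formula}]
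Let $T=Xu$. The matrices $u^jXu^{-j}$ are free copies of $X$, so $|T^k|$ and $|\Pi_k|$ have the same distribution. By \cite[Theorem 8.1]{HS}, $|T^k|^{1/k}$ converges strongly to an operator whose distribution is the law of $|z|$ under the Brown measure of $T$. This measure has no atom at $0$, since $\Delta(T)>0$. Thus $\nu_X$ is the law of $\log|z|$. The Brown measure is rotation invariant, because $u$ may be replaced by $e^{i\phi}u$. Integrating $\log|z-e^t|$ against it gives (\ref{det}).

Let $v$ be a further free Haar unitary and put $\tilde X=Xv$. The function
\[\phi_\ep(t)=\tfrac12\tau\log(|\tilde X+e^tu|^2+\ep^2)\]
is convex, being a radial subharmonic function of $e^t$ \cite{Br}. As $\ep\to0$ it decreases to (\ref{det}). Hence $\phi_\ep'(t)\to\nu_X((-\infty,t])$ unless $t$ is an atom.

We apply (\ref{subord}) with $z=i\ep$ and
\[\mathbf x=\begin{pmatrix}0&\tilde X\\ \tilde X^*&0\end{pmatrix},\qquad \mathbf y=e^t\begin{pmatrix}0&u\\ u^*&0\end{pmatrix}.\]
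For $w=i\,\mathrm{diag}(\alpha,\beta)$ with $\alpha,\beta>0$, the off-diagonal blocks of $G_{\mathbf x}(w)$ and $G_{\mathbf y}(w)$ vanish, by the rotation invariance of $v$ and $u$. Since $v$ commutes with $M_d(\CC)$ and $\varphi$ is a trace,
\begin{align*}
G_{\mathbf x}(w)&=-i\,\mathrm{diag}\big(E[(\alpha+X\beta^{-1}X^*)^{-1}],\,E[(\beta+X^*\alpha^{-1}X)^{-1}]\big),\\
G_{\mathbf y}(w)&=-i\,\mathrm{diag}\big((\alpha+e^{2t}\beta^{-1})^{-1},\,(\beta+e^{2t}\alpha^{-1})^{-1}\big).
\end{align*}
The iteration therefore preserves matrices of this form, and we may write $\omega_2=ie^{2t}\mathrm{diag}(b^{-1},a^{-1})$ with $a,b>0$. Then (\ref{subord}) says exactly that $\omega_1=i\,\mathrm{diag}(a+\ep,b+\ep)$ and that (\ref{system}) holds. Finally, with normalized traces in size $2d$,
\[\phi_\ep'(t)=-\mathrm{Re}\,\tau[\mathbf y(z-\mathbf x-\mathbf y)^{-1}]=1-\tr[\omega_2G_{\mathbf y}(\omega_2)],\]
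and the right side equals $\tr[ab(e^{2t}+ab)^{-1}]$.
\end{proof}

Let $\Gamma(\theta)$ be the integral over $(0,\theta)$ of the decreasing quantile function of $\nu_X$. It is continuous on $[0,1]$, and
\begin{equation}\label{Gamma}
\Gamma(\theta)=\lim_{k\to\infty}k^{-1}S_\theta(\Pi_k),\qquad 0<\theta<1.
\end{equation}
Clearly $\nu_{\Pi_m}$ is the dilation of $\nu_X$ by $m$. If $X$ is block triangular, with diagonal blocks $X',X''$ of sizes $d',d''$, then the determinant in (\ref{det}) factorizes \cite{Br}, and
\begin{equation}\label{mix}
\nu_X=\tfrac{d'}{d}\,\nu_{X'}+\tfrac{d''}{d}\,\nu_{X''}.
\end{equation}

We turn to intersections of subspaces. The next lemma says that two free subspaces can only meet excessively inside a constant subspace. Results of this kind appear in \cite{BBL,ACSY}. We give a direct proof, using the commutator trick of Linnell \cite{Li} and of Mai, Speicher and Yin \cite{MSY}.

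\begin{lemma}\label{meet}
Let $V,W\in M_d(\N)$ be free projections. There is a projection $F\in M_d(\CC)$ such that
\[\tau(V\wedge W)=\tau(V\wedge F)+\tau(W\wedge F)-\tau(F).\]
\end{lemma}

\begin{proof}
Let the entries of $V$ and $W$ lie in the free algebras $\N_1$ and $\N_2$. Put $K=V\wedge W$ and $K'=1-V\vee W$. We first show that
\begin{equation}\label{orth}
E(K')E(K)=0.
\end{equation}
In $L^2(\N_1*\N_2)$ let $e_0$ be the projection onto $\Omega$. Let $f$ be the projection onto the closed span of $\Omega$ and the words whose last letter is in $\N_1$. Then $f$ commutes with $\N_1$, and $f-e_0$ commutes with $\N_2$. Hence $[f,W-V]=[e_0,W]$. Since $(W-V)K=0$ and $K'(W-V)=0$, we get
\[0=K'[e_0,W]K=K'e_0K.\]
Compressing by $e_0$ gives (\ref{orth}).

Now let $F$ be the support of $E(K)$. Then $K\leq F$, so the free projections $V\wedge F$ and $W\wedge F$ have infimum $K$. Apply (\ref{orth}) to them in the corner $FM_d(\N)F$, where $E(K)$ is invertible. We find that their supremum is $F$, which is the claim.
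\end{proof}

\begin{proposition}\label{transversal}
Let $X$ be primitive. There is $m_0$ such that, for all $m\geq m_0$ and all projections $V,W$ with $V,X_1,\dots,X_m,W$ free,
\[\tau((\Pi_m\cdot V)\wedge W)=\max\big(\tau(V)+\tau(W)-1,\,0\big).\]
\end{proposition}

\begin{proof}
The inequality $\geq$ always holds. For projections $F,F'\in M_d(\CC)$ put
\[c(F,F')=\tfrac12\tau(F)+\tfrac12\tau(F')-\tau((X\cdot F)\wedge F')\ \geq\ \tfrac12|\tau(F)-\tau(F')|.\]
The trace of the infimum is $\tau(F)$ minus the rank of $(1-F')XF$. So $c$ is lower semicontinuous. If $c(F,F')=0$, then $X\cdot F=F'$, and every $a_j$ maps the range of $F$ into that of $F'$.

Choose $m_1$ such that the products of length $m_1$ of the $a_j$ span $M_d(\CC)$. Then $\sum_{i=1}^{m_1}c(F_{i-1},F_i)>0$ whenever no $F_i$ is $0$ or $1$. By compactness these sums are bounded below by a positive constant. Thus there is $m_0$ such that, for $m\geq m_0$,
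\begin{equation}\label{cost}
\sum_{i=1}^mc(F_{i-1},F_i)>1\quad\text{if no $F_i$ is $0$ or $1$.}
\end{equation}

Put $V_i=\Pi_i\cdot V$ and $V_0=V$. Let $F_m$ be given by Lemma \ref{meet} for the pair $V_m,W$. Going backwards, let $F_{i-1}$ be given by the lemma for the free pair $V_{i-1},\,X_i^{-1}\cdot F_i$, whose infimum has the same trace as $V_i\wedge F_i$. The numbers $f_i=\tau(V_i\wedge F_i)-\frac12\tau(F_i)$ then satisfy
\[f_i=f_{i-1}-c(F_{i-1},F_i),\qquad \tau(V_m\wedge W)=f_m+\tau(W\wedge F_m)-\tfrac12\tau(F_m).\]
Since $|f_i|\leq\frac12$, (\ref{cost}) shows that some $F_i$ is $0$ or $1$.

If $F_i=0$, then $f_i=0$ and $f_m\leq-\frac12\tau(F_m)$. Hence $\tau(V_m\wedge W)\leq0$.

If $F_i=1$, then $f_i=\tau(V)-\frac12$ and $f_m\leq\tau(V)-1+\frac12\tau(F_m)$. Hence $\tau(V_m\wedge W)\leq\tau(V)+\tau(W)-1$.
\end{proof}

We can now prove the free Furstenberg theorem. Let $h_k(\theta)$ be the infimum of $\ell(\Pi_k,V)$ over all projections $V$ of trace $\theta$, in any ambient algebra, such that $V,X_1,\dots,X_k$ are free.

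\begin{theorem}\label{furst}
If $X$ is primitive and $0<\theta<1$, then $h_k(\theta)/k\to\Gamma(\theta)$.
\end{theorem}

\begin{proof}
The upper bound follows from (\ref{cocycle}) and (\ref{Gamma}). Fix $0<\ep<\theta$. We claim that there is $\delta>0$ such that
\begin{equation}\label{quant}
\mu_{\theta-\ep}(W\Pi_{m_0}V)\geq\delta
\end{equation}
for all projections $V,W$ of trace $\theta$ with $V,X_1,\dots,X_{m_0},W$ free. Otherwise, take a sequence of pairs for which the left side tends to $0$, and a subsequence along which the $*$-distributions of their entries converge. In the limit we get free projections of trace $\theta$ for which $W\Pi_{m_0}V$ has rank at most $\theta-\ep$. But this rank is $\theta-\tau((\Pi_{m_0}\cdot V)\wedge(1-W))$, which equals $\theta$ by Proposition \ref{transversal}.

Write $\Pi_k=A\Pi_{m_0}$. Let $W$ be a projection of trace $\theta$ which commutes with $|A|$ and carries its largest singular values. It exists after tensoring the algebra of the entries of $A$ with $L^\infty[0,1]$, and we may keep this algebra free from the remaining variables. Put $T=W\Pi_{m_0}V$. By (\ref{quant}), $TT^*\geq\delta^2W'$ for a projection $W'\leq W$ of trace at least $\theta-\ep$. For $s<\theta-\ep$, using (\ref{inter}),
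\[\mu_s(\Pi_kV)\geq\mu_s(|A|T)\geq\delta\,\mu_s(|A|W')\geq\delta\,\mu_{s+\ep}(|A|W)=\delta\,\mu_{s+\ep}(A).\]
For the remaining values of $s$, (\ref{inter}) and (\ref{sub}) give
\[\int_{\theta-\ep}^\theta\log\mu_s(\Pi_kV)\,ds\geq S_1(\Pi_k)-S_{1-\ep}(\Pi_k)\geq k\big(S_1(X)-S_{1-\ep}(X)\big).\]
Therefore
\[h_k(\theta)\geq(\theta-\ep)\log\delta+S_\theta(A)-S_\ep(A)+k\big(S_1(X)-S_{1-\ep}(X)\big).\]
Divide by $k$, let $k\to\infty$ and then $\ep\to0$. The last term disappears because $\log|X|$ is integrable.
\end{proof}

\section{Supports and norms of products}

We begin with the norm. The splitting into creation and annihilation parts is the usual one in Haagerup inequalities; compare \cite{KeSp,dlS}.

\begin{proposition}\label{norm}
If $X$ is primitive, then $\|\Pi_k\|^2\leq Ck\rho^k$.
\end{proposition}

\begin{proof}
We may assume $\rho=1$. Let $p,q$ be as in Proposition \ref{PF}. Constants depend only on $X$. Let $\N_1$ contain the entries of $X$, and let $u_1,\dots,u_k$ be Haar unitaries, free from each other and from $\N_1$. For $0\leq j\leq k$ put $Y_j=Xu_{j+1}X\cdots u_kX$. Then $\|Y_j\|=\|\Pi_{k-j+1}\|$.

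Let $e_j^+$ and $e_j^-$ be the projections onto the words beginning with a positive and a negative power of $u_j$. If $e,e'$ are any two of these $2k$ projections, then
\begin{equation}\label{ee}
eYe'=\delta_{e,e'}\,E(Y)\,e,\qquad Y\in M_d(\N_1).
\end{equation}
We have $u_j=c_j+d_j$, where $c_j=e_j^+u_j$ and $d_j=u_je_j^-=(1-e_j^+)u_j$. By (\ref{ee}), $d_jXc_{j+1}=0$. So
\[Y_{j-1}=Xc_jY_j+XR_j,\qquad R_j=d_jXd_{j+1}X\cdots d_kX.\]
Again by (\ref{ee}), $c_j^*X^*qXc_j\leq q$, and downward induction gives $R_jpR_j^*=p(1-e_j^+)$. In particular $\|R_j\|\leq C$. With $Z_j=R_j^*X^*qXc_j$ we obtain
\begin{equation}\label{tele}
Y_{j-1}^*qY_{j-1}\leq Y_j^*qY_j+C+Z_jY_j+(Z_jY_j)^*.
\end{equation}

For $i<j$ the operator $Z_j^*pZ_i$ begins with the factor
\[u_j^*\,e_j^+X^*qXp\,(1-e_j^+)X^*e_{j-1}^-,\]
which vanishes by (\ref{ee}). The operators $p^{1/2}Z_j$ thus have orthogonal ranges, and $\|\sum_jZ_jY_j\|^2\leq C\sum_j\|Y_j\|^2$. Summing (\ref{tele}) over $1\leq j\leq k$, we get
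\[\|\Pi_{k+1}\|^2\leq C(k+1)+C\Big(\sum_{i=1}^k\|\Pi_i\|^2\Big)^{1/2}.\]
By induction, $\|\Pi_k\|^2\leq Lk$ for any $L\geq\|X\|^2$ with $L\geq C+C\sqrt L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Since $\tau(|\Pi_k|^2)=\tr\,\eta^k(1)$, we always have
\[\max\mathrm{Supp}(\nu_X)\leq\tfrac12\log\rho\leq\lim k^{-1}\log\|\Pi_k\|.\]

Suppose that $X$ is primitive. The second inequality is an equality by Proposition \ref{norm}. For the first, we replace $X$ by $q^{1/2}Xq^{-1/2}$, which changes neither $\nu_X$ nor $\rho$. Then $Y=X^*X-\rho$ satisfies $E(Y)=0$.

Let $V$ be a projection of trace $\theta$, free from $X$. In the free product of the two algebras, let $e$ project onto the words beginning with a letter from the algebra of $X$. Then $(1-e)Y(1-e)=0$ and $eVe=E(V)e\leq d\theta$. Hence $\|VYV\|\leq2\|Y\|\sqrt{d\theta}$. For small $\theta$ this gives
\[\ell(X,V)\geq\tfrac\theta2\log\big(\rho-2\|Y\|\sqrt{d\theta}\big).\]
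By (\ref{cocycle}) and (\ref{Gamma}), the same bound holds for $\Gamma(\theta)$. Divide by $\theta$ and let $\theta\to0$.

If $X$ is not primitive, we use induction on $d$. By Proposition \ref{PF} we may assume that $X$ is block triangular. The off-diagonal block of $\Pi_k$ is a sum of $k$ terms, each made of a product of copies of $X'$, a bounded factor, and a product of copies of $X''$. So the exponential growth rate of the norm is the larger of the rates for $X'$ and $X''$. By (\ref{mix}), the same is true of the edge of the support.
\end{proof}

\section{Lyapunov spectra of large random matrices}

Assume (A1)--(A3). Then $C_0=\sup_N\EE\,\tau(\log^-|X^{(N)}|)$ is finite, and $\Delta(X)>0$ by Fatou's lemma. Fix $\theta\in(0,1)$ and $\theta_N\to\theta$ with $dN\theta_N$ an integer. We will prove that, as $\min(k,N)\to\infty$,
\begin{gather}
\EE\max\big(k^{-1}S_{\theta_N}(\Pi^{(N)}_k)-\Gamma(\theta),\,0\big)\to0,\label{U}\\
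\liminf k^{-1}\EE\,S_{\theta_N}(\Pi^{(N)}_k)\geq\Gamma(\theta).\label{L}
\end{gather}

These two statements imply i) and ii) of Theorem \ref{main}. Indeed, together they give $k^{-1}S_{\theta_N}(\Pi_k^{(N)})\to\Gamma(\theta)$ in $L^1$. Letting $k\to\infty$ first, we also get
\[\frac1{dN}\sum_{j\leq dN\theta_N}\gamma_j\to\Gamma(\theta).\]
The left sides are concave in $\theta_N$, so their slopes converge wherever $\Gamma$ is differentiable. This is convergence of the quantile functions.

The upper bound (\ref{U}) needs no primitivity. Fix $m$. By (A1), (A2) and successive conditioning, $S_{\theta_N}(\Pi_m^{(N)})\to S_\theta(\Pi_m)$ in probability. These variables are dominated by a sum of $m$ copies of $\tau(\log^+|X^{(N)}|)$, which is bounded in $L^2$. Cut $\Pi_k^{(N)}$ into products of length $m$ and a remainder, and use (\ref{sub}). We obtain (\ref{U}) with $S_\theta(\Pi_m)/m$ in place of $\Gamma(\theta)$. Now let $m\to\infty$.

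For the lower bound we follow one step at a time. We write $V_N\to V$ if the blocks of $V_N$ converge in $*$-distribution to the entries of $V$.

\begin{lemma}\label{step}
Let $V_N\to V$ be deterministic projections with $\tau(V_N)=\theta_N$. Take $V$ free from $X$.

i) $X^{(N)}\cdot V_N\to X\cdot V$ in probability.

ii) If $E(1-V)$ is invertible, then $\liminf\EE\,\ell(X^{(N)},V_N)\geq\ell(X,V)$.
\end{lemma}

\begin{proof}
i) Put $Y_N=X^{(N)}V_NX^{(N)*}$ and $f_\delta(y)=\min(y/\delta,1)$. The support of $Y_N$ is $X^{(N)}\cdot V_N$. Its $L^1(\tau)$-distance to $f_\delta(Y_N)$ is $\theta_N-\tau(f_\delta(Y_N))$. By (A2) this converges to $\theta-\tau(f_\delta(XVX^*))$, which tends to $0$ with $\delta$ because $X$ is injective. The claim follows by applying (A2) to $f_\delta(Y_N)$.

ii) By (\ref{cocycle}) and uniform integrability, it is enough to prove the lower bound in probability. In case (a) of (A3), (\ref{inter}) gives
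\[\ell(X^{(N)},V_N)\geq S_{\theta_N-\ep}(X^{(N)}V_N)+S_1(X^{(N)})-S_{1-\ep}(X^{(N)}).\]
Each term converges in probability to its free counterpart, and we let $\ep\to0$.

In case (b), suppose that $E(1-V)\geq2c>0$. Given $\ep>0$, choose $\delta>0$ with $\tau(1_{[0,\delta]}(|X|))<\ep$, and put $W=1_{[0,\delta)}(|X^{(N)}|)$. With probability tending to one, the range of $W$ lies in $\CC^d\otimes G$, where $\dim G\leq d^2\ep N$. By invariance, the span $G$ of the components of this range is uniformly distributed given its dimension.

The compression of a fixed $N\times N$ contraction to a uniform subspace of dimension at most $\ep'N$ is within $C\sqrt{\ep'}$ of its normalized trace in norm, with probability tending to one. This is the standard consequence of concentration on the sphere and a net argument. Applying it to the blocks of $V_N$, with $\ep$ small enough, we get $W(1-V_N)W\geq cW$. Equivalently, $\|V_NW\|^2\leq1-c$. Hence
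\[V_N|X^{(N)}|^2V_N\geq\delta^2V_N(1-W)V_N\geq c\,\delta^2V_N.\]
The singular values of $X^{(N)}$ on $V_N$ thus stay in a compact subset of $(0,\infty)$, and (A2) gives $\ell(X^{(N)},V_N)\to\ell(X,V)$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
It remains to prove (\ref{L}). Fix $m>m_0$. We claim that
\begin{equation}\label{block}
\liminf_{N\to\infty}\ \inf_{V_N}\EE\,\ell(\Pi_m^{(N)},V_N)\geq h_{m-m_0}(\theta)-C_0m_0,
\end{equation}
where $V_N$ runs over all deterministic projections of trace $\theta_N$.

Take an almost minimizing sequence, and a subsequence which realizes the lower limit and along which $V_N\to V$. Realize $V$ free from the $X_i$. Put $V_{N,i}=\Pi_i^{(N)}\cdot V_N$ and $V_i=\Pi_i\cdot V$. The factor $X_i^{(N)}$ is independent of $V_{N,i-1}$. So Lemma \ref{step} i) gives inductively $V_{N,i}\to V_i$ in probability, and we may pass to a subsequence on which this holds almost surely. By (\ref{cocycle}),
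\[\ell(\Pi_m^{(N)},V_N)=\sum_{i=1}^m\ell(X_i^{(N)},V_{N,i-1}),\]
and each term has conditional expectation at least $-C_0$.

For $i\geq m_0$ the matrix $E(1-V_i)$ is invertible. Otherwise $V_i$ would dominate a rank one projection $F\in M_d(\CC)$, whereas Proposition \ref{transversal} gives $\tau(V_i\wedge F)<\tau(F)$. So Lemma \ref{step} ii) applies conditionally to the last $m-m_0$ terms. By Fatou's lemma their expected sum is asymptotically at least
\[\ell(X_m\cdots X_{m_0+1},V_{m_0})\geq h_{m-m_0}(\theta).\]
This proves (\ref{block}).

The bound (\ref{block}) is uniform in the subspace, so it can be applied conditionally to consecutive groups of $m$ factors. The remaining factors contribute at least $-C_0m$. By (\ref{cocycle}), the left side of (\ref{L}) is at least $(h_{m-m_0}(\theta)-C_0m_0)/m$. By Theorem \ref{furst}, this tends to $\Gamma(\theta)$ as $m\to\infty$.
\end{proof}

For polynomials we check (A3) in its form (b). This requires only a crude bound on the determinant, not its convergence. The proof is in the Appendix.

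\begin{proposition}\label{detbound}
Under the hypotheses of Theorem \ref{main}, the variables $\tau(\log^-|X^{(N)}|)$ are bounded in $L^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Conditions (A1) and (A2) are classical \cite{MS}, and (A3) follows from Proposition \ref{detbound}. So $\Delta(X)>0$ and (\ref{U}) holds. We prove (\ref{L}) by induction on $d$. The primitive case, which includes $d=1$, has been settled.

If $X$ is not primitive, some $\Pi_m$ is block triangular. It is again a polynomial, in $mr$ variables. It suffices to prove (\ref{L}) for this polynomial, since by (\ref{sub}) completing a product to a length divisible by $m$ raises $\EE\,S_{\theta_N}$ by at most a constant. We may therefore assume that $X$ is block triangular.

Free semicirculars satisfy no non-trivial polynomial identity. Hence $P$ itself is block triangular, and so is $\Pi=\Pi_k^{(N)}$. The two diagonal blocks of $P$ satisfy the hypotheses of the theorem. If $\Pi',\Pi''$ are the diagonal blocks of $\Pi$, then $\wedge^{j'}\Pi'\otimes\wedge^{j''}\Pi''$ is a compression of $\wedge^{j'+j''}\Pi$. By the induction hypothesis, the left side of (\ref{L}) is at least
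\[\tfrac{d'}d\,\Gamma_{X'}(\theta')+\tfrac{d''}d\,\Gamma_{X''}(\theta'')\]
for all $\theta',\theta''\in(0,1)$ with $d'\theta'+d''\theta''=d\theta$. By (\ref{mix}), the supremum of this expression is $\Gamma(\theta)$. This proves i) and ii).

For iii), unitary invariance gives
\[\EE[X^{(N)}(b\otimes I)X^{(N)*}]=\eta_N(b)\otimes I,\]
where $\eta_N\to\eta$. Thus $\EE\|\Pi_k^{(N)}\|^2\leq dN\,\tr\,\eta_N^k(1)$, and $\limsup\gamma_1\leq\frac12\log\rho$. The opposite inequality follows from i) and Theorem \ref{growth}.
\end{proof}

\section{More applications and examples}

\begin{example}[Transfer matrices]\rm
We prove Corollary \ref{wegner}. The limit is
\[X=\begin{pmatrix}\lambda-\sigma x&-1\\1&0\end{pmatrix},\]
with $x$ a standard semicircular. Its coefficients span the same space as the matrix unit $e_{11}$ and $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The products $e_{11}^2$, $e_{11}J$, $Je_{11}$, $J^2$ span $M_2(\CC)$, so $X$ is primitive.

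Conditions (A1) and (A2) are standard for Wigner matrices \cite{MS}. Since $|\det X^{(N)}|=1=\Delta(X)$, condition (A3)(a) holds, with $\tau(\log^-|X^{(N)}|)=\tau(\log^+|X^{(N)}|)$. Theorem \ref{general} gives the convergence. Taking a Schur complement in (\ref{det}),
\[2\int\max(\gamma,t)\,d\nu_X(\gamma)-t=\log\Delta(\lambda-\sigma x-y_t),\qquad y_t=e^tu+e^{-t}u^*.\]

Let $\lambda=0$ and $t\neq0$, and put $\phi_\ep(t)=\frac12\varphi\log(|\sigma x+y_t|^2+\ep^2)$. As in Section 3, this function is convex, and $\phi_\ep'(t)\to2\nu_X((-\infty,t])-1$ away from atoms. We have $|y_t|^2=2\cosh2t+u^2+u^{-2}$, so
\[\varphi\big[(\kappa^2+|y_t|^2)^{-1}\big]=\frac1R,\qquad R=\sqrt{(\kappa^2+2\cosh2t)^2-4}.\]

Let $\mathbf x,\mathbf y$ be the Hermitizations of $\sigma x$ and $y_t$. Since $\mathbf x$ is semicircular over $M_2(\CC)$, the matrix $\omega_2$ is characterized by
\[\omega_2=i\ep-E[\mathbf x\,G_{\mathbf y}(\omega_2)\,\mathbf x].\]
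The symmetry $u\mapsto-u$ gives $G_{\mathbf y}(i\kappa)=-i\kappa/R$. Hence $\omega_2=i\kappa$, where $\kappa>0$ solves $\kappa(1-\sigma^2/R)=\ep$. It follows that
\[\phi_\ep'(t)=\tfrac12\varphi\Big[\frac{\partial_t|y_t|^2}{\kappa^2+|y_t|^2}\Big]=\frac{2\sinh2t}{R}.\]
As $\ep\to0$ we have $R\to\max(\sigma^2,2|\sinh2t|)$. Therefore
\[d\nu_X(t)=\frac{2\cosh2t}{\sigma^2}\,1_{\{2|\sinh2t|\leq\sigma^2\}}\,dt.\]
The quantiles of this measure are those of Corollary \ref{wegner}.
\end{example}

\begin{example}[Necessity of primitivity]\label{kifer}\rm
Let $X^{(N)}$ equal $J\otimes I_N$ with probability $1/N$, and $\mathrm{diag}(2,\frac12)\otimes I_N$ otherwise. Conditions (A1)--(A3) hold with $X=\mathrm{diag}(2,\frac12)$, and $\nu_X$ is carried by $\pm\log2$. However, the rare factors $J$ exchange the expanding and the contracting direction, and all Lyapunov exponents of $X^{(N)}$ vanish. This is Kifer's example \cite{Ki}.
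\end{example}

\appendix

\section{Proof of Proposition \ref{detbound}}

Put $g=|\det P(H_1,\dots,H_r)|^2$. Since $\tau(\log^+|X^{(N)}|)$ is bounded in $L^2$, it suffices to show that $\|\log^-g\|_{L^2}\leq CN$. Constants depend only on $P$. By the usual linearization with unipotent row and column operations, there are fixed $D\times D$ matrices $b_i$ such that, for all $N$,
\[g=\Big|\det\Big(b_0\otimes I+\sum_{i=1}^rb_i\otimes H_i\Big)\Big|^2.\]

We first compare $g$ with its mean. Let $\xi_j$ be the Gaussian vector formed by the entries of $H_1,\dots,H_r$ in the positions $(\alpha,\beta)$ with $\max(\alpha,\beta)=j$. These vectors are independent. Each occurs in only $D$ rows and $D$ columns of the determinant, so $g$ has degree at most $4D$ in each.

Put $g_j=\EE[g\,|\,\xi_1,\dots,\xi_j]$. Given $\xi_1,\dots,\xi_{j-1}$, this is a non-negative polynomial in $\xi_j$ of degree at most $4D$, with mean $g_{j-1}$. The Carbery--Wright inequality \cite{CW}, whose constant does not depend on the number of variables, gives
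\[\PP(g_j\leq\ep g_{j-1})\leq C\ep^{1/(4D)}.\]
Together with Markov's inequality, this yields $\|\log(g_j/g_{j-1})\|_{L^2}\leq C$. Summing over $j$,
\[\|\log g-\log\EE g\|_{L^2}\leq CN.\]

It remains to show that $\EE g\geq e^{-CN}$. Write $H_i=U_i\Lambda_iU_i^*$, with independent Haar unitaries $U_i$ and with the eigenvalues in $\Lambda_i$ in random order. Fix the $\Lambda_i$, and put $\mathcal U=\bigoplus_iI_D\otimes U_i$, which has size $M=rDN$.

By the Cauchy--Binet formula, the determinant is a linear combination of products of a minor of $\mathcal U$ and a minor of $\mathcal U^*$. These products span a translation invariant space of functions on $U(N)^r$, of dimension at most $16^M$. The reproducing kernel of such a space is constant on the diagonal and equal to the dimension. Hence
\begin{equation}\label{supbound}
\max_Ug\leq16^M\,\EE_U\,g.
\end{equation}

Choose $n_0$ such that $\det P$ does not vanish identically on Hermitian tuples of size $n_0$, nor on those of size $n_0+1$. For $n\in\{n_0,n_0+1\}$, let $q_n$ be the Haar average of $|\det P|^2$ over the $n\times n$ tuples with prescribed eigenvalues. It is a non-zero, non-negative polynomial in these $rn$ eigenvalues.

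For large $N$ we can split $\{1,\dots,N\}$ into intervals $I$ of lengths $n_0$ and $n_0+1$. Taking the $U_i$ block diagonal gives
\[\max_Ug\geq\prod_Iq_{|I|}(\Lambda_I),\]
where $\Lambda_I$ consists of the eigenvalues with indices in $I$.

The mean eigenvalue density of the GUE is bounded uniformly in $N$, and the eigenvalues form a determinantal process. By Hadamard's inequality, the density of $\Lambda_I$ is therefore bounded uniformly in $N$. Let $\mathcal E$ be the event that $\|H_i\|\leq3$ for all $i$; its probability tends to one. Since $\log^-q_n$ is locally integrable, $\EE[\log q_{|I|}(\Lambda_I)\,|\,\mathcal E]\geq-C$. Jensen's inequality now gives $\EE\max_Ug\geq e^{-CN}$, and (\ref{supbound}) completes the proof. \qed

\end{document}
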